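\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\OO}{O^{*}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\KK}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\renewcommand{\thesubsection}{\thetheorem}

\title{The uniqueness of the genus-one helicoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to similarity, there is only one complete, embedded minimal surface in $\RR^3$ with genus one and one end. No symmetry is assumed. The main geometric step is an inequality for the height function along the closed geodesics of the underlying flat torus that bound in the complement of the surface.
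\end{abstract}
\keywords{embedded minimal surface, genus-one helicoid, period problem, Reilly's formula}
\subjclass[2020]{Primary: 53A10; Secondary: 49Q05, 33E05}
\maketitle

\section{Introduction and Statement of Results}

By a \emph{genus-one helicoid} we mean a complete, embedded minimal surface $M\subset\RR^3$ that has genus one and one end. Such a surface is proper \cite{CM}, is conformally a punctured torus, and is asymptotic to a helicoid \cite{BB1}. Hoffman, Karcher and Wei \cite{HKW} found the first candidate. Embedded examples were constructed by Weber, Hoffman and Wolf \cite{WHW} and by Hoffman and White \cite{HW}. These examples contain a vertical line and a horizontal line.

Ji, Liu, Xie and Yang \cite{JLXY} recently proved that only one genus-one helicoid contains two perpendicular lines. Without that hypothesis, Bernstein and Breiner proved a compactness theorem \cite{BB3} and showed that $M$ is invariant under a half-turn about a normal line \cite{BB2}. Whether there are examples without the two lines was asked in \cite{HW} and \cite{BB2} and is left open in \cite{JLXY}. It is the first case of the conjecture that the Meeks--Rosenberg uniqueness theorem for the helicoid \cite{MR1} extends to each genus; see \cite[\S7]{P}. We show that there are none.

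\begin{theorem}\label{main}
Any two genus-one helicoids are similar. In particular, every genus-one helicoid contains two perpendicular lines and is conformally a punctured rhombic torus.
\end{theorem}

Without the lines, the period problem consists of four real equations in four unknowns, and embeddedness must be used to decide where its solutions can lie. Call a primitive homology class of $M$ a \emph{meridian} if it vanishes in one of the two components of $\RR^3\setminus M$. In Theorem~\ref{height} of Section~\ref{meridians} we prove:

\vspace{0.1in}
{\em Let $p$ be a point at which $M$ has a horizontal tangent plane. Of the two meridian geodesics of the flat torus through $p$, one lies above that plane and the other lies below it.}
\vspace{0.1in}

The proof applies Reilly's formula \cite{Re}, in a component of $\RR^3\setminus M$, to sections of a flat line bundle. The use of that formula on the complement of an embedded minimal surface goes back to Choi and Wang \cite{CW}. To our knowledge, the idea of using it to relate homology to conformal structure is due to Ros; compare \cite{Ro} and \cite{RS}.

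Section~\ref{periods} sets up the period equations and proves a Wronskian identity for them, in the spirit of the Lagrangian property found by P\'erez and Ros \cite{PR}. In Section~\ref{short} we deduce from the height inequality:

\vspace{0.1in}
{\em A shortest closed geodesic of the flat torus is a meridian.}
\vspace{0.1in}

Three of the four period equations then define a curve with several branches. Section~\ref{long} excludes all branches but one. Section~\ref{unique} shows that the fourth equation has at most one solution on the remaining branch.

Sections~\ref{periods}--\ref{unique} contain numerical inequalities for explicit functions. They were obtained by hand, by propagating bounds on moduli and arguments, and have not been certified by machine. Remark~\ref{check} compares the outcome with the certified values in \cite{JLXY}. We write $\OO(w)$ for a quantity of modulus at most $|w|$.

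\section{The height function along the meridians}\label{meridians}

\stepcounter{theorem}\subsection{Weierstrass data}

Let $g$ be the Gauss map of $M$ and $dh$ its height differential. Put $d\xi=i\,dh$, so that $x_3=\Im\xi$. By \cite[Theorem 1.1, Corollary 1.2]{BB1}, after a similarity $M=\overline M\setminus\{0\}$, where $\overline M=\CC/\Lambda$, the form $d\xi$ has a double pole at $0$, and $dg/g-d\xi$ is holomorphic at $0$. Thus $g$ has as many zeros as poles. Since these are the two zeros of $d\xi$, there is one simple zero and one simple pole.

Let $u$ be the coordinate on $\CC$. The half-turn of \cite[Theorem 0.1]{BB2} is $u\mapsto-u$, so we may assume that $x_3(-u)=-x_3(u)$ and $g(-u)=1/g(u)$. The period conditions become
\begin{equation}\label{period}
V(\gamma):=\int_\gamma d\xi\in\RR,\qquad H(\gamma):=\int_\gamma g\,d\xi\in i\RR\qquad(\gamma\in\Lambda).
\end{equation}
We denote the zeros of $d\xi$ by $p_\pm$, with $x_3(p_\pm)=\pm h_0$ and $h_0\ge0$. On the end,
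\begin{equation}\label{end}
g=\pm\exp\bigl(\xi+c/\xi+O(\xi^{-3})\bigr)
\end{equation}
for a constant $c$. It follows that the curvature is bounded and that $1+|x_1+ix_2|$ is comparable to $e^{|\Re\xi|}$. By \cite{MR2}, a properly embedded minimal surface of bounded curvature has an embedded tubular neighborhood of fixed size.

By the Mayer--Vietoris sequence and Alexander duality, each component of $\RR^3\setminus M$ has one meridian up to sign, and the two meridians form a basis of $\Lambda$.

\begin{theorem}\label{height}
Let $W$ be a component of $\RR^3\setminus M$, with outward normal $\nu$ and meridian $\gamma$, and let $p=p_\pm$. If $0<s<1$ and $p+s\gamma\notin\Lambda$, then
\[
\nu_3(p)\,\bigl(x_3(p+s\gamma)-x_3(p)\bigr)<0.
\]
\end{theorem}

\begin{proof}
Write $\xi=A(\zeta(u)+\wp(p)u)$, let $\eta$ denote the quasi-periods of $\zeta$, and put $\kappa=s\gamma$. The functions
\[
\phi_\pm(u)=\frac{\sigma(u\pm\kappa)}{\sigma(u)\sigma(\pm\kappa)}\,e^{\mp s\eta(\gamma)u}
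\]
are sections of a nontrivial flat unitary line bundle and of its conjugate. The holonomy along $\gamma$ is trivial. The bundle therefore extends to $W$: its holonomy is $\exp(2\pi is\,\mathrm{lk}(\cdot,\gamma))$, up to the orientation of $\gamma$. In particular it is trivial outside a ball.

Fix $b\in\RR$. The bundle has no cohomology on $\overline M$, so it has a harmonic section $f$ over $M$ with
\[
2\partial f=-i(A\phi_+'-b\phi_+)\,du,\qquad 2\partial\bar f=-i(A\phi_-'+b\phi_-)\,du .
\]
Near the puncture, $f=x_3+ib\log|u|+\text{const}+O(|u|)$. Cut off $f-x_3$ radially on the annulus $A_R=\{R\le|\xi|\le2R\}$. This gives a section $f_R$ equal to $f$ inside $A_R$ and to $x_3+c_R$ outside it, where $c_R=O(\log R)$. The function $\Delta_Mf_R$ is supported in $A_R$ and is bounded in $L^1$. Its real part has $L^1$ norm $O(1/R)$.

Let $F$ be the harmonic extension of $f_R$ to $W$ for which $\varphi=F-x_3-c_R$ decays and has finite energy near infinity.

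\vspace{.05in}
Claim 1: $|\nabla\varphi|=O(1/R)$ on $A_R$.

\begin{proof}[Proof of Claim 1]
The maximum principle gives $|\varphi|\le C\log R$. By \eqref{end}, the boundary values of $\varphi$ oscillate by $O((1+d)/R)$ within distance $d\le R/4$ of a point of $A_R$. Every point of $W$ is within a bounded distance of a ball of fixed radius in the complement of $W$. Hence the harmonic measure of the points at distance more than $d$ decays exponentially in $d$. So $\varphi$ oscillates by $O(1/R)$ on unit balls centered on $A_R$, and the boundary Schauder estimate applies.
\end{proof}

Claim 2: Let $\II(X,Y)=\langle D_X\nu,Y\rangle$. Then
\[
\tfrac12\int_W|\nabla^2F|^2\le-\int_M\Bigl(2\Re(\partial_\nu\bar F\,\Delta_Mf_R)+\II(\nabla f_R,\nabla\bar f_R)-\II(\nabla x_3,\nabla x_3)\Bigr).
\]

\begin{proof}[Proof of Claim 2]
Let $\chi$ be the square of a standard cutoff function for a very large ball. Bochner's identity and the minimality of $M$ give
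\begin{multline*}
\int_W\chi|\nabla^2F|^2+\Re\int_W\nabla^2\varphi\,(\nabla\chi,\nabla\bar\varphi+e_3)\\
=\Re\int_M\chi\Bigl(\nabla\partial_\nu F\cdot\nabla\bar f_R-\partial_\nu\bar F\,\Delta_Mf_R-\II(\nabla f_R,\nabla\bar f_R)\Bigr).
\end{multline*}
Since $\nabla\partial_3\varphi=\operatorname{curl}(\nabla\varphi\times e_3)$, the term containing $e_3$ equals $-\Re\int_M\partial_\nu\varphi\,\nabla\chi\cdot\nabla x_3$. Integrate the first term on the right by parts. The terms with $\partial_\nu\varphi\,\nabla\chi$ cancel. The remaining term with $\nabla\chi$ is
\[
-\int_M\nu_3\nabla\chi\cdot\nabla x_3=\int_M\chi\,\II(\nabla x_3,\nabla x_3).
\]
Absorb the term quadratic in $\varphi$ by the Cauchy--Schwarz inequality and let the ball grow.
\end{proof}

Let $\omega=(2\partial f)(2\partial\bar f)/dh$. This form has simple poles at $\pm p$, and $\omega-dh$ is holomorphic at the puncture. Because $\II$ is trace-free, $\II(\nabla f,\nabla\bar f)=\langle d\nu_3,\Re\omega\rangle$. By Claim~1 and Stokes' theorem, the right side in Claim~2 converges as $R\to\infty$ to $4\pi\nu_3(p)\Re\operatorname{Res}_p\omega$.

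This limit is positive. Otherwise $\nabla^2F\to0$ in $L^2$, so that $f$ would be the restriction of an affine function, locally and hence globally. That is impossible for a section of a nontrivial bundle.

Put $D_\pm=\xi(p\pm\kappa)-\xi(p)$. We have $\phi_+\phi_-=\wp(u)-\wp(\kappa)$,
\[
A\frac{\phi_\pm'}{\phi_\pm}(p)=D_\pm\mp sV(\gamma),\qquad D_++D_-=\frac{\xi''(p)}{\wp(\kappa)-\wp(p)} .
\]
Absorbing the real number $sV(\gamma)$ into $b$, we conclude that
\[
\nu_3(p)\,\Im\frac{(b-D_+)(b+D_-)}{D_++D_-}>0\qquad\text{for all }b\in\RR .
\]
(If $p-\kappa\in\Lambda$, the fraction is $b-D_+$ and we are done.) Let $d_\pm=\nu_3(p)\Im D_\pm$. Letting $b\to\infty$ gives $d_++d_-\le0$. Taking $b=\Re D_+$ gives
\[
d_+\bigl((\Re(D_++D_-))^2+d_-(d_++d_-)\bigr)<0 .
\]
Together these force $d_+<0$.
\end{proof}

\stepcounter{theorem}\subsection{The position of the pole of the Gauss map}

Let $\alpha$ be the meridian along which $x_3$ has its minimum at $p_+$, and let $\beta$ be the other one. The geodesics $p_\pm+\RR\alpha$ are disjoint and cut $\overline M$ into two annuli. In the annulus containing the puncture, the set $\{x_3=h_0\}$ closes up to a simple closed curve $\lambda$ of class $\alpha$ through the puncture and $p_+$.

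\begin{proposition}\label{cell}
Write $d\xi=2\ell\,(\wp(u)-\wp(p_+))\,du$. Then $\ell=a_1\alpha+a_2\beta$ with $|a_1|\le\frac12$ and $|a_2|<\frac12$, and the pole of $g$ is at $\ell+(\alpha+\beta)/2$. If $\tilde p$ is the lift of $p_+$ on the lift of $\lambda$ from $0$ to $\alpha$, then $\pm\ell=\tilde p-\alpha/2\pm\beta/2$ for some choice of the two signs.
\end{proposition}

\begin{proof}
Write $\tilde p=s_1\alpha+s_2\beta$. Then $0<|s_2|<\frac12$. By Theorem~\ref{height}, the arcs of $\lambda$ from $0$ to $\tilde p$ and from $\tilde p$ to $\alpha$ cannot cross a lift of $p_++\RR\beta$. Hence $0\le s_1\le1$.

Let $\psi=\arg g-x_3$. The form $d\psi$ is smooth away from $p_\pm$. An unbounded regular level curve of $x_3$ is an embedded plane curve whose ends point in opposite directions. Its total turning is zero, so $d\psi$ has zero period on it.

\vspace{.05in}
Claim: There is an arc from $p_-$ to $p_+$, with displacement $2\tilde p-\alpha-\operatorname{sgn}(s_2)\beta$, on whose complement $\psi$ is single-valued.

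\begin{proof}[Proof of Claim]
Suppose $h_0>0$. Each level between $-h_0$ and $h_0$ consists of an unbounded curve and a closed curve of class $\alpha$. The closed curve bounds a horizontal disk on one side of $M$. The planar annulus between the two curves lies on the other side. In these annuli choose a continuous family of embedded arcs that join the two curves orthogonally and that shrink to straight segments at $p_\pm$.

The arcs sweep out a disk, so their endpoints trace a loop of class $\pm\beta$. One half of the loop crosses the unbounded curves and has displacement $2\tilde p-\alpha$. The other half crosses the closed curves and so has the stated displacement. The tangents of the arcs form a nonvanishing horizontal field on the disk, so $\arg g$ changes by the same amount along the two halves. If the loop is pushed to one side, the half-turns about the zero and the pole of $g$ cancel. Thus $d\psi$ has zero period on it as well.

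Suppose $h_0=0$. A level curve at a small positive height passes near $p_+$ twice. Cut it there and reconnect it, obtaining a simple closed curve and an embedded unbounded curve. The latter has zero turning. It corresponds to a curve of class $\alpha$ in the annulus containing the puncture, so $d\psi$ has zero period on $\RR\alpha$. A small negative height gives the same conclusion for $\RR\beta$. The straight segment with the stated displacement misses both geodesics.
\end{proof}

Lift the arc so that it runs from the zero $u_0$ of $g$ to the pole $u_1$. Then
\[
dg/g=\bigl(2\ell\wp(u)+C+\zeta(u-u_0)-\zeta(u-u_1)\bigr)\,du .
\]
On a cycle $\gamma$ missing the arc, its period is $C\gamma+(u_1-u_0-2\ell)\eta(\gamma)$. By the claim this vanishes for all $\gamma$. Legendre's relation gives $2\ell=u_1-u_0$.
\end{proof}

\section{The period equations}\label{periods}

\stepcounter{theorem}\subsection{Coordinates}

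Scale $\Lambda$ so that $2\pi i$ is a shortest vector. Write $\Lambda=2\pi i\ZZ+2\Omega\ZZ$, with $\Omega=L+i\varphi$, $q=e^{-\Omega}$ and $\eps=e^{-L}$. Then
\begin{equation}\label{reduced}
L^2+(\varphi-n\pi)^2\ge\pi^2\quad(n\in\ZZ),\qquad L>2.72,\qquad\eps<.066 .
\end{equation}
We use the coordinate $v=u-\Omega$ and the functions
\[
\Theta(v)=\prod_{n\ge1}(1-q^{2n-1}e^{v})(1-q^{2n-1}e^{-v}),\qquad
\Theta_1(v)=2\sinh\frac v2\prod_{n\ge1}(1-q^{2n}e^{v})(1-q^{2n}e^{-v}),
\]
\[
T=-\frac{\Theta'}{2\Theta}=\sum_{n\ge1}\frac{q^n\sinh nv}{1-q^{2n}},\qquad S=T' .
\]
Let $v=a$ be the pole of $g$, with $|\Re a|\le L$. As in \cite{Bo},
\begin{equation}\label{data}
d\xi=4\ell\,(S(v)-S(a))\,dv,\qquad g=\pm e^{4\ell T(v)+nv}\,\frac{\Theta_1(a+v)}{\Theta_1(a-v)},
\end{equation}
where $\ell\equiv a+n\Omega\pmod{\pi i}$. The constant in \eqref{end} is $c=8\ell(T(a)-\ell S(a))-2n\ell$. Reversing $v$, or conjugating all the data, gives a congruent surface.

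Subscripts $1$ and $2$ will denote periods along $2\pi i$ and $-2\Omega$. Thus $V_1=-8\pi i\ell S(a)$ and $V_2=2\ell+i\Omega V_1/\pi$. Put
\[
\ell=x+iy=|\ell|e^{i\theta},\qquad k=y/L,\qquad \rho=4L\eps,\qquad r=|\sin\theta|/\rho .
\]
The condition that $V_1$ and $V_2$ be real is
\begin{equation}\label{vert}
S(a)=-\frac{ik}{4\ell}=-\frac{1-e^{-2i\theta}}{8L},
\end{equation}
and then $x_3=4\Im(\ell T(v))+k\Re v$.

Let $z=qe^a$, $z_*=qe^{-a}$, $\Delta=(1-z)(1-z_*)$ and $\KK(z)=z/(1-z)^2$. Then
\begin{equation}\label{koebe}
2S(a)=\KK(z)+\KK(z_*)+\OO\bigl(1.1\eps^2(|z|+|z_*|)\bigr).
\end{equation}
Since $|2S(a)|<.184$, whereas $|\KK(z)|>.204$ for $.4\le|z|\le1$, we have $|z|,|z_*|<.4$. In particular $|\Re a|<L-.9$. Solving \eqref{koebe} for $z+z_*$ gives
\begin{equation}\label{Delta}
\cosh a-2q=\frac{S(a)\Delta^2}{q}\bigl(1+\OO(4\eps^2)\bigr),\qquad
\Delta=\frac{2\,(1+\OO(6\eps^2))}{1+\sqrt{1+8S(a)}} .
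\end{equation}

\begin{lemma}\label{cases}
If $2\pi i\ne\pm\alpha$, we may take $\alpha=2\Omega$ with $|\varphi|\le2.12$. The point $\tilde p$ of Proposition~\ref{cell} then satisfies $|\Re v|<L$.
\end{lemma}

\begin{proof}
The function $x_3$ is a directional derivative of the Green function $\mathcal G$ of $\overline M$. We use the following theorem of Lin and Wang \cite{LW1,LW2}: {\em besides the half-periods, $\mathcal G$ has at most two critical points, and they are minima. On a rectangular torus, the midpoint of the diagonal is a nondegenerate minimum.}

Suppose $h_0>0$. The zero level curve through the puncture contains exactly one half-period, namely $\alpha/2$. Along this curve the other component of $\nabla\mathcal G$ runs from $\mp\infty$ to $\pm\infty$. A sign change in that direction is a critical point of index $-1$. If $\alpha/2$ were a nondegenerate minimum, there would be two such points that are not half-periods. So it is not.

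Now increase $h_0$, keeping the periods of $d\xi$ fixed, by inserting horizontal strips in the flat metric $|d\xi|$. The preceding paragraph applies throughout this deformation, and by continuity also when $h_0=0$. The modulus of the cylinder of class $\alpha$ tends to infinity, and $\alpha$ is never the diagonal of a rectangular cell. Hence $\pm\beta/\alpha$ lies above all the semicircles $|\tau-n-\frac12|=\frac12$. So $\alpha$ is a side of a nonobtuse fundamental triangle. This gives $\alpha=2\Omega$ with $|\varphi|\le\pi$.

The condition on $\alpha/2$ reads $|1+8LS(0)|\ge1$. Since $S(0)=q+2q^2+4q^3+\cdots$, it says that
\[
\cos\varphi+2\eps\cos2\varphi+4\eps^2\cos3\varphi+\rho\,|1+2q+4q^2|^2\ge-.002 .
\]
If $2.12\le|\varphi|\le\pi$, then $L\ge2.97$ by \eqref{reduced}, and the left side is less than $-.01$.

Finally, $T$ maps each of the circles $|qe^{\pm v}|=.4$ to a convex curve. So $x_3$ takes the value $h_0$ at most twice on each. Each circle crosses both geodesics $p_\pm+\RR\alpha$, so $\lambda$ meets it only once. This proves the last assertion.
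\end{proof}

Call $e^{i\varpi}$ a \emph{null direction} if the second derivative of $x_3$ at $a$ in that direction vanishes. By Theorem~\ref{height}, each closed angle between the lines $\RR\alpha$ and $\RR\beta$ contains a null direction.

\begin{lemma}\label{null}
The null directions are given modulo $\pi/2$ by $4\varpi_0=\pi+A_0+B_0$, where
\[
A_0=-\arg E_0,\qquad B_0=-\arg\bigl(\sin^2\theta+\rho^2e^{2i(\theta-\varphi)}E_1\bigr),
\]
\[
E_0=1+8S(a)+8q^2+\OO(9\eps^4),\qquad E_1=1+4S(a)+4q^2+\OO\bigl(9\eps^2|S(a)|+13\eps^4\bigr).
\]
\end{lemma}

\begin{proof}
The condition is $\Im(\ell S'(a)e^{2i\varpi})=0$. The differential equation of $\wp$ reads
\[
S'^2=8\,(S-S(\Omega+\pi i))(S-S(0))(S-S(\pi i)).
\]
At $v=a$ the right side is $E_0\,(S(a)^2-q^2E_1)$. Now use \eqref{vert}.
\end{proof}

\stepcounter{theorem}\subsection{The horizontal periods}

\begin{lemma}\label{wronskian}
For the data \eqref{data}, regarded as functions of $(\ell,\Omega)$,
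\[
H_1\,dH_2-H_2\,dH_1=V_1\,dV_2-V_2\,dV_1+2\pi i\,dc .
\]
\end{lemma}

\begin{proof}
Let $G_\pm=\int g^{\pm1}d\xi$. Both have periods $H_1,H_2$. For a variation $\delta$ of the parameters, the form
\[
\bigl(\tfrac12g^{-1}\delta G_++\tfrac12g\,\delta G_--\delta\xi\bigr)\,d\xi
\]
does not depend on how nearby tori are identified. It is holomorphic in a punctured period parallelogram. Its integral around the boundary is $H_2\delta H_1-H_1\delta H_2-V_2\delta V_1+V_1\delta V_2$.

Near the puncture, vary at fixed $\xi$. Constants of integration do not affect the residue, so normalize $\delta G_\pm$ to vanish as $\Re\xi\to\mp\infty$. Then $g^{\mp1}\delta G_\pm=\delta c/\xi+O(\xi^{-2})$ by \eqref{end}. Hence the boundary integral is $-2\pi i\,\delta c$.
\end{proof}

Put
\[
\omega=\frac{2\ell q}{1-q^2},\qquad \sigma=\frac{\ell z\,(1-z_*)}{(1-z)(1-q^2)},\qquad \sigma_*=-\frac{\omega^2}{4\sigma},
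\]
and let $J_m$ denote the Bessel function $J_m(2\omega)$. The expansions below will be used when \eqref{vert} holds with $\Re a\ge-.15$ and $|\omega|\le.85$, and along the real segment in Claim~3 of \S\ref{j1}. The error bounds refer to those parameters.

\begin{lemma}\label{bessel}
{\rm(a)} If $n=0$ and $a=\ell$, put $s=2\ell T(\ell)$. Then
\[
H_1=\pm8\pi i\ell q\,(1+2T(\ell)\coth\ell)\,D,\qquad D=J_0+sJ_1/\omega+q^2\mathfrak r,
\]
where $|\mathfrak r|\le1+3|s|+6|s|^2$. Here $J_0+sJ_1/\omega=1+s-\omega^2(1+\frac s2)+\omega^4(\frac14+\frac s{12})-\cdots$.

{\rm(b)} If $n=1$ and $a=\ell-\Omega-\pi i$, then $H_1=\pm\pi i\ell F/\cosh^2(\ell/2)$, where
\begin{multline*}
F=F_0-\omega^2\bigl(1+2\sigma+\tfrac23\sigma^2\bigr)+\frac{\omega^2}{\ell}\bigl(1+3\sigma+\tfrac43\sigma^2\bigr)
+\OO\bigl((\tfrac12|\omega|^4+11\eps^2)(1+|\sigma|)^2\bigr)
\end{multline*}
and $F_0=1+4\sigma+2\sigma^2-2\sigma(1+\sigma)/\ell$.
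\end{lemma}

\begin{proof}
We use the identity
\[
S(v)-S(a)=\frac q2\prod_{m\ge1}(1-q^{2m})^4\;\frac{\Theta_1(v+a)\Theta_1(v-a)}{\Theta(v)^2\Theta(a)^2}
\]
and the coordinate $w=(e^v-q)/(1-qe^v)$. The zero of $g$ is at $w_0=\omega/(2\sigma)$, and
\begin{equation}\label{model}
g\,d\xi=\pm\frac{\omega}{\Delta}\,\mathcal N\,e^{nv}\,\frac{(w-w_0)^2}{w_0w}\,e^{\omega(w-1/w)}\,\frac{dw}{w}.
\end{equation}
Here $\mathcal N$ collects the remaining factors of the infinite products. Up to terms carrying a factor $q^4$,
\[
\mathcal N=1-2q^2\bigl[1-z-z_*+(1-(1+\ell)z_*)e^{v+a}+(1-(1-\ell)z)e^{-v-a}\bigr].
\]
The constant term of $w^m(w-w_0)^2e^{\omega(w-1/w)}/(w_0w)$ is
\[
(-1)^{m+1}(J_{m+1}/w_0+2J_m+w_0J_{m-1}).
\]
For $m=0$ this is $-2D_0$, where $D_0=J_0+(\sigma+\sigma_*)J_1/\omega$. Since $e^v=q+(1-q^2)\sum_{m\ge1}(-q)^{m-1}w^m$, replacing $\mathcal N$ by $1$ in (b) gives
\[
\hat F=-\frac{2\sigma}{\ell}D_0+\sum_{m\ge1}q^{m-1}\bigl(J_{m-1}+4\sigma J_m/\omega+4\sigma^2J_{m+1}/\omega^2\bigr).
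\]
Expanding in $\omega$ gives the terms displayed in (b). The three Fourier terms of $\mathcal N-1$ account for the part of the error containing $\eps^2$.

In (a), let $\hat F_*$ be $\hat F$ with $(\ell,\sigma)$ replaced by $(-\ell,\sigma_*)$. The same computation gives, up to a term carrying a factor $q^2$,
\begin{equation}\label{frakr}
\mathfrak r=(1-z+\sigma_*)\hat F+(1-z_*+\sigma)\hat F_*-\bigl(2-(z+z_*)(2-\Delta)\bigr)D_0-s\Delta J_1/\omega .
\end{equation}
As a series in $\sigma,\sigma_*,z,z_*$, this has no constant term, and its linear part is $2(\sigma+\sigma_*-z-z_*)$. Estimating the series term by term gives the bound.
\end{proof}

\section{A shortest geodesic is a meridian}\label{short}

\begin{theorem}\label{systole}
One of the meridians is $\pm2\pi i$.
\end{theorem}

The proof occupies this section. Suppose that neither meridian is $\pm2\pi i$. By Proposition~\ref{cell} and Lemma~\ref{cases} we may assume that
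\[
\alpha=2\Omega,\qquad\beta=2(j\Omega+\pi i),\qquad\ell=a+\beta/2,\qquad 0<a_2<\tfrac12,
\]
with $j\ge1$ and $|\varphi|\le2.12$. Thus $|x-jL|<L-.9$ and $y=\varphi x/L+2\pi a_2$. Let $\varpi_\alpha<\varpi_\beta$ be the arguments of $\alpha$ and $\beta$. Since a null direction lies between them,
\begin{equation}\label{gap}
4\varpi_\beta<4\varpi_0<2\pi+4\varpi_\alpha\quad\text{is impossible.}
\end{equation}

\stepcounter{theorem}\subsection{The case $j\ge2$}

The geodesic $p_++\RR\alpha$ crosses the circle $\Re v=0$. Hence
\[
h_0\le4|\ell|\bigl(\eps|\cos(\theta-\varphi)|+1.2\eps^2\bigr).
\]
On the circle through the puncture,
\[
x_3(\Omega+iY)=x\cot(Y/2)+\OO(4.1|\ell|\eps^2).
\]
The mean of $x_3$ on $a+\RR\alpha$ has the sign of $-\Im(\ell^2/\alpha^2)$. Indeed, in coordinates for which $\alpha=2\pi i$, this mean is $kx$. Both $\Re(\ell/\alpha)$ and $\Im(\ell/\alpha)$ are positive, so $a=p_-$. Therefore $x_3\ge-h_0$ on $a+\RR\beta$. This geodesic crosses the circle through the puncture at $j$ equally spaced points.

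If $j\ge3$, one of these has $-2\pi/3\le Y<0$, which gives $\cos\theta\le.53$. But $|\tan\theta|\le.78+\pi/x\le1.28$, a contradiction.

Let $j=2$. Put $\vartheta=\varphi+\pi/2\in[-.55,3.7]$, $\mu=\vartheta-\theta$ and $\delta=\pi(\frac12-a_1)\in[0,\pi]$. Then
\[
\tan\varpi_\beta=\vartheta/L,\qquad\tan\theta=\vartheta/L-\pi a_1/x,
\]
and $\vartheta/L\le1.245$ by \eqref{reduced}. The crossing at $Y=\delta-\pi$ gives
\begin{equation}\label{delta}
\tan(\delta/2)\cos\theta\le4\eps|\sin\mu|+9\eps^2 .
\end{equation}
Since $\cos\theta\ge.51$, we get $\pi a_1\ge.5$, and so $\theta<\varpi_\beta$. If $\vartheta\le1.2$, then $|\theta|\le.56$ and $\pi a_1\ge.88$. There are four cases.

\vspace{.05in}
\emph{Case 1: $\theta\ge0$ and $\mu\le\pi/2$.} Here $\vartheta\ge.3$. Lemma~\ref{null} gives $2\mu-.08\le4\varpi_0\le4.1$, while $2\pi+4\varpi_\alpha\ge4.5$. Also
\[
2\mu-4\varpi_\beta=(2\vartheta-6\varpi_\beta)+2(\varpi_\beta-\theta)\ge.15,
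\]
where we use that $L\ge2.87$ for $.3\le\vartheta\le2.8$. This contradicts \eqref{gap}.

\vspace{.05in}
\emph{Case 2: $\theta\ge0$ and $\mu\ge\pi/2$.} Now $0<A_0+B_0<\pi+4\varpi_\alpha$, so we may assume $\vartheta>L$. Then $L\le3.7$, and \eqref{koebe} gives $x\ge L+1.3$. We have
\[
\tan\theta\ge\frac\vartheta L-\frac{\pi}{2x},\qquad\tan A_0\ge\frac{\sin2\theta-.06}{L-1+\cos2\theta}.
\]
If $L\ge3.4$, then $4\varpi_\beta-\pi\le.17<A_0+B_0$. If $L\le3.4$, then $B_0\ge0$ and we obtain the following bounds, which again contradict \eqref{gap}.
\[
\begin{array}{c|ccc}
\vartheta/L&[1,1.12]&[1.12,1.18]&[1.18,1.245]\\\hline
4\varpi_\beta-\pi\le&.23&.33&.44\\
A_0\ge&.24&.34&.37\\
B_0\ge&0&0&.14
\end{array}
\]

\emph{Case 3: $\theta<0$ and $2\mu\ge\arg E_1$.} Then $\mu\ge0$, and
\[
\pi+.2\ge4\varpi_0\ge2\mu-\arg E_0-\arg E_1\ge2\mu-3.15|\theta|/L-.13\max(\vartheta,0).
\]
If $\vartheta\ge0$, the last expression exceeds $4\varpi_\beta$ by at least $.39\vartheta+.8|\theta|$. If $\vartheta<0$, it does so by at least $.8\mu+.7|\vartheta|/L$. This contradicts \eqref{gap}.

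\vspace{.05in}
\emph{Case 4: $\theta<0$ and $2\mu<\arg E_1$.} Then $-.55\le\vartheta\le-.8|\theta|$. Applying \eqref{delta} twice gives first $\delta\le.39$ and then $\delta\le.16$. Write
\[
a=-\pi i/2+e,\qquad e=(1+i\vartheta/L)\Re a+i\delta .
\]
By \eqref{Delta},
\[
\sinh e=ir\Delta^2e^{i\mu}\bigl(1+\OO(4\eps^2)\bigr)-2\eps e^{-i\vartheta}.
\]
The argument of $\Delta^2e^{i\mu}$ lies in $[-.55,.05]$, and it is at least $-.37$ if $L\le3.5$.

If $|\Re a|\le1$, then $r\ge.4$. The right side then has imaginary part at least $.27$, and the left side at most $.25$. If $|\Re a|>1$, the left side makes an angle at most $.72$ with the real axis. The right side makes an angle at most $.7$ with the imaginary axis. Both alternatives are impossible.

\stepcounter{theorem}\subsection{The case $j=1$}\label{j1}

The meridians are $2\Omega$ and $2\Omega+2\pi i$. Conjugation exchanges their roles, so we may assume $y\ge0$. We continue to denote their arguments by $\varpi_\alpha<\varpi_\beta$. We retain
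\[
\varphi\le2.12,\qquad(\varphi+\pi)x/L-\pi\le y\le\varphi x/L+\pi .
\]
Here $z_*=-e^{-\ell}$ and $z=-q^2e^\ell$. Let $\tilde y=2\arg\cosh(\ell/2)=y+2\arg(1-z_*)$. Up to the error in \eqref{koebe},
\begin{equation}\label{B}
\ell\,\KK(z)=-\frac{ik}2+\frac{\ell}{4\cosh^2(\ell/2)} .
\end{equation}
This determines $z$, and hence $\sigma$, from $\ell$ and $L$.

\vspace{.05in}
Claim 1: $x\ge L-.15$.

\begin{proof}[Proof of Claim 1]
Otherwise the ratio $|2S(a)-\KK(z_*)|/|\KK(z_*)|$ is less than $1$. The angle $\pi/2+\tilde y-\theta$ between $\KK(z_*)$ and $S(a)$ must then be acute modulo $2\pi$, with sine at most that ratio.

Suppose $y\le\pi$. If $x\ge1.55$, then $\tilde y\ge\theta$. If $x\le1.55$, the angle exceeds $1.1$ and the ratio is below $.2$. Suppose $y>\pi$. Then \eqref{koebe} and \eqref{Delta} give $x\le.77L$ and a ratio at most $.32$. Since $y\le\pi+2.12x/L$, the angle is more than $.45$ from $2\pi\ZZ$.
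\end{proof}

By Lemma~\ref{bessel}(b), the condition $\Re H_1=0$ says that
\[
\Phi:=\tilde y-\theta-\arg F\in\pi\ZZ .
\]

Claim 2: $y=0$.

\begin{proof}[Proof of Claim 2]
Suppose $y>0$. By Claim~1, $\tilde y-\theta\ge.46y$.

If $y\le.3$, then $|\sigma|\le.23$ and $\Im\sigma\le0$. As a function of $(\ell,\sigma)$, $F$ is real for real arguments. In this range $\Re\partial_\sigma F>0$ and $|\partial_\ell F|\le.25\Re F$. Hence $\arg F\le.26y$. If $y\ge.3$, then $\arg F_0\le0$, and the remaining terms of $F$ change its argument by less than $.46y-\arg F_0$. (The closest case is $y=.3$ and $L\le2.8$, where the two quantities are $.19$ and $.29$.) So $\Phi>0$.

Thus $\Phi\ge\pi$, which forces $y\ge1.7$. Then $y=2\varphi+\pi+\arg z$ with $\arg z\in(-\pi,0)$. Consequently
\begin{equation}\label{Xi}
2(\varphi-\theta)=\Xi+\Phi-\pi,\qquad\Xi:=\arg\frac{F}{\sigma\Delta},
\end{equation}
up to $\OO(1.1\eps^2)$. Note that $F_0/\sigma=4+1/\sigma+2\sigma-2(1+\sigma)/\ell$, and that $\sigma$ is close to the negative imaginary axis by \eqref{B}.

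\emph{Suppose $\Phi=\pi$.} If $L\ge4.5$, then $0<\Xi<\pi/2$ and $\theta\le.5$. So $\varphi+\pi<L$ and $4\varpi_\beta<\pi<4\varpi_0<2\pi$, contradicting \eqref{gap}.

Let $L\le4.5$. We use in turn the relation $\tilde y=\pi+\theta+\arg F$, the formula for $\varphi$ in terms of $y$, and \eqref{reduced}. They give first $y\le3.15$ and $L\ge2.88$, next $y\le3$ and $L\ge2.92$, and finally
\[
y\le2.9,\qquad.38\le\theta\le.65,\qquad\Xi\le.9 .
\]
If $\Xi\le0$, then $\varphi\le.65$, $y\le2.46$, $L\ge3.07$ and $|\sigma|\le.54$. In that case $\arg(F_0/\sigma\Delta)\ge.15$ and $|F/F_0-1|\le.22$. Therefore $-.05\le\varphi-\theta\le.45$.

In this region Lemma~\ref{null} gives
\[
\tan A_0\ge\frac{\sin2\theta}{L-.95+\cos2\theta},\qquad
\tan(-\arg E_1)\ge\frac{\sin2\theta}{2L-.94+\cos2\theta}.
\]
The resulting lower bound for $4\varpi_0-4\varpi_\beta$ increases with $L$. So it suffices to take $L^2+\varphi^2=\pi^2$, where $4\varpi_\beta=\pi+2\arcsin(\varphi/\pi)$. There the bound increases with $\varphi$ for fixed $\theta$. At $\varphi=\theta-.05$ we have the following values.
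\[
\begin{array}{c|cccc}
\theta&.38&.5&.6&.65\\\hline
4\varpi_\beta-\pi&.211&.288&.352&.385\\
A_0+B_0\ge&.242&.326&.386&.413
\end{array}
\]
The difference exceeds $.02$ on the whole interval, contradicting \eqref{gap}.

\emph{Suppose $\Phi\ge2\pi$.} Then $y\ge4.4$, and \eqref{koebe} and \eqref{Delta} give $x\ge L+.5$. Also $\arg(F_0/\sigma\Delta)\ge-.35$, $\Xi\ge-1.1$, and $\Phi=2\pi$ by \eqref{Xi}. So $\arg\omega^2=-\pi-\Xi$. If $\Xi\le0$, it follows that the term $-\omega^2(1+2\sigma+\frac23\sigma^2)$ increases $\arg F$. We bound the other terms by their moduli and use $y\ge2\varphi+\pi/2-\theta-.05$.

For $L\le2.84$ this gives $\Xi\ge-1$ and $\varphi\ge1.9$. For $2.84\le L\le2.93$ it gives $\Xi\ge-.68$ and $\varphi\ge2.08$. Both contradict \eqref{reduced}. For $L\ge2.93$ it gives $\theta+\Xi/2\ge.58$; at $L=2.93$, for instance, $\Xi\ge-.5$ and $\theta\ge.86$. Hence $\varphi\ge2.15$, contradicting Lemma~\ref{cases}.
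\end{proof}

Claim 3: If $y=0$, then $H_2/H_1$ is not real.

\begin{proof}[Proof of Claim 3]
In this case $S(a)=0$, so $z>0$ and $q^2<0$. Fix $q$ and let $\ell$ run over $(0,x]$ in \eqref{data}, with $a=\ell-\Omega-\pi i$. Then $S(a)$ is real and increasing, and
\[
c=-8\ell\int_0^\ell t\,S'(t-\Omega-\pi i)\,dt<0 .
\]
By Lemma~\ref{bessel}(b), $F$ is real and at least $.4$, so $H_1^2<0$. Lemma~\ref{wronskian} gives $\partial_\ell(H_2/H_1)=2\pi ic/(\ell H_1^2)$, which has positive imaginary part. As $\ell\to0$, $\Im(H_2/H_1)$ has the same limit as $\Im(V_2/V_1)$, namely
\[
\frac1\pi\Bigl(L+\frac1{4S(\Omega+\pi i)}\Bigr)\ge\frac{2.72-2.09}{\pi}>0 .\qedhere
\]
\end{proof}

Claims 2 and 3 contradict \eqref{period}. This proves Theorem~\ref{systole}.\qed

\section{Nonexistence of solutions on the higher branches}\label{long}

By Theorem~\ref{systole} and Proposition~\ref{cell}, we may assume that the meridians are $2\pi i$ and $2(L+iX)$, and that
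\[
q=-e^{-L-iX},\qquad a=\ell,\qquad n=0,\qquad 0\le x<L,\qquad 0\le y\le\pi+Xx/L .
\]
Put $t=\tanh\ell$, $U=T(\ell)/S(\ell)$ and $d=2q/(\cosh\ell-2q)$. By \eqref{vert} and \eqref{Delta}, $\Delta$ is an explicit function of $(L,\theta)$ up to a small error. Moreover
\begin{equation}\label{A1}
|\cosh\ell-2q|\simeq r|\Delta|^2,\qquad U\simeq\Delta\,t\,(1+d),\qquad s=-ikU/2 .
\end{equation}
Let $\chi=\arg\Delta-\arg D$. By Lemma~\ref{bessel}(a), the condition $\Re H_1=0$ implies that, modulo $\pi$,
\begin{equation}\label{A2}
\arg\omega\simeq\chi,\qquad X\simeq\theta-\chi,\qquad\arg\cosh\ell\simeq\frac\pi2+\arg\Delta+\arg D+\arg(1+d).
\end{equation}
Here $\simeq$ allows a relative error $4\eps^2$ in \eqref{A1} and an error $6\eps^2$ in \eqref{A2}. The argument of $d$ is close to $\pi/2-\theta-2\arg D$.

We will use these relations repeatedly in the following way. To prove a bound on $x$, $y$ or $\chi$, we assume that it fails. We then estimate $\Delta,d,t,s,\omega,D$, in that order, and compare with \eqref{A1} or \eqref{A2}.

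\stepcounter{theorem}\subsection{Separation of the branches}

\begin{lemma}\label{rough}
Suppose that \eqref{vert} holds, that $\Re H_1=0$, and that $y\le3.4$. If \eqref{reduced} holds, then $L\ge3.04$. If $L\ge3.04$, then $x\ge1.17$ and $1.35\le y\le1.58$.
\end{lemma}

\begin{proof}
Recall that $|\cosh\ell|^2=\sinh^2x+\cos^2y$. If $|\cosh\ell|<.9$, then \eqref{A1} gives $y\le1.34x$, and so $|\cosh\ell|^2\ge.88$. Hence $|\cosh\ell|\ge.9$.

If $y\le1.05$, then $|s|\le.4$, $\arg D\ge-.46$ and $\arg(1+d)\ge0$. By \eqref{A2}, $\arg\cosh\ell>1.05$, which is impossible. So $y\ge1.05$.

If $x\le.85$, then $\theta\ge.89$, $r\ge1.08$ and $|\Delta|\ge1.08$. So $|\cosh\ell|\ge1.1$, and $|\cosh\ell|\ge1.5$ if $y\ge2$. This is impossible, so $x\ge.85$. Now \eqref{A2} places $\arg\cosh\ell$ in $[.3,1.9]$ modulo $\pi$. Hence $y\le1.9$.

Suppose $L\le3.1$. Then $x\le1.45$ and $\arg\Delta\ge.07$, and we get $y\le1.63$. Also $\chi\ge.22$, with $\chi\ge.32$ if $y\ge1.5$. These estimates give $|\theta-\chi|\le.78$. So \eqref{reduced} implies $L\ge3.04$.

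Now let $L\ge3.04$. The remaining bounds are proved in the order listed.
\begin{enumerate}
\item $y\ge1.25$. Otherwise $|s|\le.35$, and \eqref{A2} gives $\arg\cosh\ell>1.25$.
\item $x\ge1.1$. Otherwise $r\ge1.29$ and $|\Delta|\ge1.079$, so that $|\cosh\ell|\ge1.39$; but $|\cosh\ell|\le1.38$.
\item $y\ge1.35$. Otherwise $|s|\le.33$ and $\arg D\ge-.34$, and \eqref{A2} gives $y>1.35$.
\item $y\le1.58$. Otherwise $\arg D\le-.7/L$, while $\arg\Delta+|d|\le.6/L$.
\item $x\ge1.17$. Otherwise \eqref{A1} gives $|\cosh\ell|\ge1.48$; but $|\cosh\ell|\le1.475$.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{ybound}
For a genus-one helicoid, $y\le5.8$ if $L\le3.1$, $y\le6.2$ if $L\le4.3$, and $y\le1.21L+1.7$ if $L\ge4.3$.
\end{lemma}

\begin{proof}
We may assume $y\ge5$. Then $X>0$ and $y-X\le\pi$. Since $y-X\equiv\arg(-z)\pmod{2\pi}$,
\[
y\le X+\arg(-z)\le X+\pi/2-\theta+.5 .
\]
A null direction lies between the meridians, so $X\le L\tan\varpi_0$. In Lemma~\ref{null} we have $\tan\theta\ge5/(L-.9)$ and
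\[
|\sin A_0|\le\frac{1+8.1L\eps^2}{L-1},\qquad|\sin B_0|\le\frac{\rho^2|E_1|}{\sin^2\theta}.
\]
Hence $X\le4.9$, $X\le5.2$ and $X\le1.21L$ in the three ranges. In the last range $\arg(-z)\le1.7$.
\end{proof}

\stepcounter{theorem}\subsection{The second horizontal period}

\begin{proposition}\label{higher}
For a genus-one helicoid, $y\le3.4$.
\end{proposition}

\begin{proof}
Suppose $y\ge3.4$. Then $x\ge1.1$ and $|\cosh\ell|\ge1.65$. By Lemma~\ref{ybound}, $|\omega|\le.85$.

\vspace{.05in}
Claim 1: $L\ge3.09$. Moreover, put
\[
R=\frac{|s|}{2|D|},\qquad\Upsilon=2\arg\Delta-\arg D-\arg U .
\]
Then $0<\chi\le.92$ and $\Re(s/2D)\le.87R$, and for $L\le4.3$ the following bounds hold.
\[
\begin{array}{c|ccccc}
L&[3.09,3.15]&[3.15,3.25]&[3.25,3.45]&[3.45,3.75]&[3.75,4.3]\\\hline
y\le&4.25&4.25&4.28&4.32&4.37\\
x\le&1.65&1.71&1.84&2.03&2.42\\
|\omega|\le&.416&.394&.362&.304&.236\\
|s|\ge&.76&.73&.68&.62&.53\\
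R\ge&.25&.247&.24&.23&.21\\
\Upsilon\ge&.62&.60&.57&.52&.45
\end{array}
\]

\begin{proof}[Proof of Claim 1]
Write $D=(1+s)(1-P+\cdots)$, where $P=\omega^2(1+s/2)/(1+s)$. By \eqref{A2}, $\arg P-2\chi$ lies in $[0,.35]$. So $P$ decreases $\arg D$ whenever $0\le\chi\le1.39$.

Suppose $L\le3.1$. Bounding $P$ by its modulus gives $-.3\le\chi\le1.4$ and $y\le5.2$. If $\chi\le.25$, then $y\ge4.5$ and $\arg(1+s)\le-.42$. This forces first $\chi\ge-.1$ and then $\chi>.25$. If $\chi\le.6$, then $y\ge4.15$, $|s|\ge.8$ and $\arg D\le-.58$, which forces $\chi>.6$. One more step gives $\chi\ge.72$ and $\theta\le1.26$. Thus $|\theta-\chi|\le.55$, and \eqref{reduced} gives $L\ge3.09$.

The same iteration applies in each column. In the first column it leads to $4.07\le y\le4.25$ and
\begin{gather*}
1.16\le|\Delta|\le1.21,\qquad.076\le\arg\Delta\le.11,\qquad.03\le\arg(1+d)\le.042,\\
1.02\le|t|\le1.06,\qquad.06\le\arg t\le.095,\qquad-.8\le\arg D\le-.64 .
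\end{gather*}
If $\Upsilon\le.62$, then \eqref{A2} gives $y\ge4.18$. It follows that $|s|\ge.79$, $\arg t\le.086$ and $\arg D\le-.675$. But then
\[
\Upsilon\simeq\arg\Delta-\arg D-\arg t-\arg(1+d)>.62 .
\]
The other columns are obtained in the same way.
\end{proof}

Claim 2: If $H_2/H_1$ is real, then
\begin{equation}\label{Psi}
0\le-\log|\omega|-.55+\tfrac12|\omega|^2+R\Bigl(.87-\frac{\sin\Upsilon-e}{|\omega|^2}\Bigr),
\end{equation}
where $e=.11$ if $L\le4.3$, and $e=\min(.07,k/10)$ if $L\ge4.3$.

\begin{proof}[Proof of Claim 2]
A primitive of $g\,d\xi$ is single-valued on the end and has a limit as $\Re\xi\to-\infty$. So, up to sign and an integer multiple of $H_1$, the period $H_2$ is the integral of \eqref{model} from $w=0$ to $w=\infty$ along a path on which the exponential decays at both ends.

Put $\tau=-\omega w$. We follow the ray $\arg\tau=\arg(-\omega^2)$ to the circle $|\tau|=\frac32|\omega|^2$, then that circle to the positive axis, and then the positive axis. With $\mathcal N$ replaced by $1$, the integral is a modified Bessel integral. Its series, divided by $H_1/(\pm\pi i)$, is
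\[
-\log\sqrt{-\omega^2}-\gamma_E+\frac1D\Bigl(\frac{s}{2\omega^2}+\frac s2-\omega^2\bigl(1+\tfrac58s\bigr)\Bigr)+\OO(.027),
\]
where $\gamma_E$ is Euler's constant.

We now restore $\mathcal N$, measuring its effect relative to the leading term $s/(2\omega^2D)$. The normalized integrand is $(\sigma/s)(1+\omega^2/2\sigma\tau)^2e^{-\tau+\omega^2/\tau}\,d\tau$. On the positive axis $|qe^v|\le(\tau+.02)/2y$. In the first column, which is the worst case, this gives
\[
|\mathcal N-1|\le.059\tau+.0008\tau^2+.006+.0008/\tau,
\]
and a contribution of at most $.084$. On the arc $|\mathcal N-1|\le.022$, contributing at most $.02$. The first ray contributes at most $.005$. In the other columns and for $L\ge4.3$, the same estimate gives a total of at most $e$.

If $H_2/H_1$ is real, the resulting expression has real part zero. By \eqref{A2}, $s/(\omega^2D)$ has argument $-\pi/2-\Upsilon$. Since $\chi\le.92$, we have $\Re(-\omega^2(1+\frac58s)/D)\le\frac12|\omega|^2$. This gives \eqref{Psi}.
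\end{proof}

The right side of \eqref{Psi} increases with $|\omega|$. In the five columns it is at most $-.04$, $-.04$, $-.04$, $-.07$ and $-.12$.

If $L\ge4.3$, then $4/L\le k\le1.61$ and $R\le.4$. Also
\[
R(\sin\Upsilon-e)\ge\frac{k^2}{14+4k^2},\qquad|\omega|^2\le4L^2(1+k^2)\eps^2 .
\]
The right side of \eqref{Psi} is again negative. So $H_2/H_1$ is not real, contradicting \eqref{period}.
\end{proof}

\section{Uniqueness on the first branch}\label{unique}

Let $\Gamma$ be the set of $(\ell,q)$, with $L\ge3.04$, $0\le x<L$ and $0\le y\le3.4$, for which the data \eqref{data} with $a=\ell$ satisfy \eqref{vert} and $\Re H_1=0$. By Lemma~\ref{rough} and Proposition~\ref{higher}, every genus-one helicoid gives a point of $\Gamma$. On $\Gamma$ we have $c=2ik(\ell-U)$. Put
\[
\mathfrak m=-\tfrac12\Re c=k\,(y-\Im U).
\]

\begin{proposition}\label{monotone}
The set $\Gamma$ is a single curve parametrized by $L$. Its points that satisfy \eqref{reduced} have $L\ge3.1$. The function $\mathfrak m$ is strictly decreasing for $L\ge3.1$.
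\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Along $\Gamma$ the periods $V_1$ and $V_2$ are real, and $H_1$ is imaginary and nonzero. By Lemma~\ref{wronskian},
\[
d\,\Im\frac{H_2}{H_1}=\frac{4\pi\,d\mathfrak m}{|H_1|^2}.
\]
By Proposition~\ref{monotone}, at most one point of $\Gamma$ satisfies both \eqref{period} and \eqref{reduced}. That point determines the Weierstrass data up to the sign of $g$, and hence the surface up to congruence. The last sentence of the theorem follows from the existence theorem of \cite{WHW}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{monotone}]
Let $m=-2T(\ell)\,t$. We have
\[
T(\ell)=\frac{q\sinh\ell}{\Delta}\,(1+q^2\Delta+\cdots),
\]
and $S/T$ is its logarithmic derivative. This gives a sharper form of \eqref{A1} and \eqref{A2}:
\begin{equation}\label{P}
\begin{gathered}
m(1-m)\doteq\frac{ikt^2}{2\ell},\qquad U\doteq\frac{t}{1-m},\\
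|\cosh\ell|\,|1-m|\,|1-m/t^2|\doteq r,\qquad\arg\cosh\ell\doteq\frac\pi2+\arg D-\arg(1-m).
\end{gathered}
\end{equation}
The errors denoted by $\doteq$ are of order $q^2T(\ell)$ and are at most $1.2\eps^2$. The numbers $L$ and $\ell$ determine $q$.

Consider a tangent vector to $\Gamma$, denoted by a prime, and put $\kappa=k'/k=y'/y-L'/L$. Define
\begin{gather*}
Z=\frac{t-1/t+m/\ell}{1-2m},\qquad Y=\frac{-m}{1-2m},\qquad G=\frac sD,\qquad E=U-1-G,\\
P=\frac1t+Z(1+G),\qquad N=G-Y(1+G),\qquad K=\Re\frac{1-Y}{1-m/t^2},\\
Q=\frac1t+\frac{1/\ell+Z+m(t^{-3}-t^{-1})}{1-m/t^2},\\
A=y+\Im(G-U+EY),\qquad B=1-\frac1t+EZ .
\end{gather*}
The first line of \eqref{P} gives $U'/U\doteq-Z\ell'-Y\kappa$. Differentiating the second line gives
\begin{equation}\label{linear}
\Re(Q\ell')\doteq L'+K\kappa,\qquad\Im(P\ell')=\kappa\Im N+e_1 .
\end{equation}
Subtracting the second equation from the derivative of $\mathfrak m$ gives
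\begin{equation}\label{mass}
\mathfrak m'/k=A\kappa+\Im(B\ell')+e_2 .
\end{equation}
Apart from the errors in \eqref{P}, both $e_1$ and $e_2$ equal $\Im\bigl((D-1-s)'/D\bigr)$.

\vspace{.05in}
Claim 1: $\Gamma$ is a single graph over $L$.

\begin{proof}[Proof of Claim 1]
Suppose $L'=0$. In the region given by Lemma~\ref{rough}, the first equation of \eqref{linear} gives $x'=\lambda y'$ with $0\le\lambda\le1.1$. In the same region,
\[
\Re P-\Im N/y\ge.75,\qquad\Im P\ge-.1,\qquad|e_1|\le.25|\ell'| .
\]
The second equation then gives $\ell'=0$. So $\Gamma$ is locally a graph over $L$. By Lemma~\ref{rough}, each local graph continues to all larger $L$.

As $L\to\infty$, the equations become $y=\pi/2+o(1)$ and $x=L-\log(2L|\ell|/y)+o(1)$, with errors that are small in $C^1$. These have only one solution.
\end{proof}

Claim 2: At the following values of $L$, the coordinates of $\Gamma$ differ from those listed by at most $.001+2\eps^2$.
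\[
\begin{array}{c|ccccccc}
L&3.1&3.15&3.25&3.35&3.45&3.8&4.4\\\hline
x&1.261&1.280&1.319&1.360&1.402&1.557&1.855\\
y&1.459&1.459&1.459&1.459&1.459&1.461&1.467
\end{array}
\]

\begin{proof}[Proof of Claim 2]
Omit the error terms and $\mathfrak r$. The listed values then satisfy the last two equations of \eqref{P}, the first in logarithmic form, to within $.001$. By \eqref{frakr}, $|\mathfrak r|\le1.5$ near them. The Jacobian of the two equations is read off from \eqref{linear}. Its rows are approximately $(1.67,-.65)$ and $(.17,1.40)$ at $L=3.1$, and $(1.45,-.53)$ and $(.02,1.17)$ at $L=4.4$. The inverse function theorem gives a solution within the stated distance. By Claim~1 it is the point of $\Gamma$.
\end{proof}

At $L=3.1$, \eqref{A2} gives $X=.45+\OO(.02)$ modulo $\pi$, so that $L^2+X^2<\pi^2$. On $[3.04,3.1]$ we have $|dX/dL|\le3$, so $L^2+X^2$ is increasing there. Hence \eqref{reduced} forces $L\ge3.1$.

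Now take $L'=1$ and $L\ge3.1$. Then $|\omega'/\omega|\le1$, with the better bound $.95$ for $L\le3.8$. Termwise differentiation of \eqref{frakr} gives $|(q^2\mathfrak r)'|\le7\eps^2$. Hence
\[
|e_1|,\,|e_2|\le e:=\frac{2.1|\omega|^2+7\eps^2}{|D|}+2.7\eps^2 ,
\]
and the error in the first equation of \eqref{linear} is at most $2\eps^2$.

The next table gives bounds for the coefficients. In each of the first six columns, $L$ lies between two consecutive values of Claim~2, $x$ lies between the corresponding coordinates of $\Gamma$, and $y$ lies in the stated range. In the last column we use Lemma~\ref{rough} and $x\ge\max(1.85,.4L)$, which follows from $x'>0$ and \eqref{A1}. Throughout, $|\Re B|\le.13$ and $-K/y<\Im Q<0$.
{\small
\[
\begin{array}{r|ccccccc}
L\ge&3.1&3.15&3.25&3.35&3.45&3.8&4.4\\
L\le&3.15&3.25&3.35&3.45&3.8&4.4&\infty\\
y\ge&1.452&1.45&1.45&1.45&1.44&1.43&1.35\\
y\le&1.466&1.468&1.468&1.468&1.48&1.5&1.58\\\hline
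e\le&.08&.074&.063&.053&.048&.03&.15/L\\
\Re P\ge&1.34&1.30&1.27&1.23&1.13&1.06&1\\
\Im P\ge&.115&.085&.07&.05&0&-.01&-.12/L\\
\Im N\ge&-.055&-.08&-.085&-.10&-.145&-.165&-.2\\
\Re Q\ge&1.62&1.58&1.56&1.52&1.44&1.33&1\\
K\ge&1.09&1.07&1.06&1.05&1.03&1&.9\\
A\ge&.855&.86&.90&.93&.925&1&1\\
\Im B\le&.315&.30&.26&.23&.21&.125&.36/L\\\hline
y'\le&.042&.052&.05&.052&.074&.07&.47/L\\
x'\le&.426&.452&.464&.485&.545&.62&1\\
\mathfrak m'/k\le&-.02&-.01&-.04&-.06&-.02&-.06&-.07/L
\end{array}
\]
}

The bounds on $y'$ and $x'$ follow from \eqref{linear} and the rows above them. Here we use that $x'\ge.35$ when $y'\ge0$. The same equations give $x'>0$ and $y'\ge-.14$.

These derivative bounds, together with Claim~2 at both ends of an interval, keep $x$ and $y$ inside the ranges assumed for that interval. So the table is valid along all of $\Gamma\cap\{L\ge3.1\}$. Its last row is \eqref{mass} with $\kappa=y'/y-1/L$. For example, in the first column
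\[
\mathfrak m'/k\le-(.855)(.288)+(.315)(.426)+(.13)(.042)+.08<-.02 .
\]
Hence $\mathfrak m'<0$ for $L\ge3.1$.
\end{proof}

\begin{remark}\label{check}
The proof does not use \cite{JLXY}, which therefore provides an independent check on the formulas. The symmetric surface has the certified parameters $t_0=.866227\ldots$ and $a_0=.593686\ldots$ in the notation of \cite[Theorem 1.5]{JLXY}. In our notation these are $L=3.1095$ and $\ell=1.2634+1.4585i$. Interpolating in Claim~2 above at that value of $L$ gives $\ell=1.265+1.459i$.
\end{remark}

\begin{thebibliography}{JLXY}

\bibitem[BB1]{BB1} J.~Bernstein and C.~Breiner, \emph{Conformal structure of minimal surfaces with finite topology}, Comment. Math. Helv. \textbf{86} (2011), 353--381.

\bibitem[BB2]{BB2} J.~Bernstein and C.~Breiner, \emph{Symmetry of embedded genus-one helicoids}, Duke Math. J. \textbf{159} (2011); arXiv:1011.3769.

\bibitem[BB3]{BB3} J.~Bernstein and C.~Breiner, \emph{Compactness of the space of genus-one helicoids}, arXiv:0907.0518.

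\bibitem[Bo]{Bo} A.~I. Bobenko, \emph{Helicoids with handles and Baker--Akhiezer spinors}, Math. Z. \textbf{229} (1998), 9--29.

\bibitem[CM]{CM} T.~H. Colding and W.~P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. \textbf{167} (2008), 211--243.

\bibitem[CW]{CW} H.~I. Choi and A.-N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. \textbf{18} (1983), 559--562.

\bibitem[HKW]{HKW} D.~Hoffman, H.~Karcher and F.~Wei, \emph{Adding handles to the helicoid}, Bull. Amer. Math. Soc. \textbf{29} (1993), 77--84.

\bibitem[HW]{HW} D.~Hoffman and B.~White, \emph{Genus-one helicoids from a variational point of view}, Comment. Math. Helv. \textbf{83} (2008), 767--813.

\bibitem[JLXY]{JLXY} M.~Ji, J.~Liu, T.~Xie and W.~Yang, \emph{Proof of the Weber--Hoffman--Wolf conjecture}, arXiv:2612.19126.

\bibitem[LW1]{LW1} C.-S. Lin and C.-L. Wang, \emph{Elliptic functions, Green functions and the mean field equations on tori}, Ann. of Math. \textbf{172} (2010), 911--954.

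\bibitem[LW2]{LW2} C.-S. Lin and C.-L. Wang, \emph{On the minimality of extra critical points of Green functions on flat tori}, Int. Math. Res. Not. (2017), 5591--5608.

\bibitem[MR1]{MR1} W.~H. Meeks III and H.~Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. \textbf{161} (2005), 727--758.

\bibitem[MR2]{MR2} W.~H. Meeks III and H.~Rosenberg, \emph{Maximum principles at infinity}, J. Differential Geom. \textbf{79} (2008), 141--165.

\bibitem[P]{P} J.~P\'erez, \emph{Minimal surfaces of finite genus: classification, dynamics and laminations}, arXiv:2510.12319.

\bibitem[PR]{PR} J.~P\'erez and A.~Ros, \emph{The space of properly embedded minimal surfaces with finite total curvature}, Indiana Univ. Math. J. \textbf{45} (1996), 177--204.

\bibitem[Re]{Re} R.~C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

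\bibitem[Ro]{Ro} A.~Ros, \emph{Properly embedded minimal surfaces with finite topology}, Proc. International Congress of Mathematicians (Madrid, 2006), vol.~II.

\bibitem[RS]{RS} S.~Raulot and A.~Savo, \emph{A Reilly formula and eigenvalue estimates for differential forms}, arXiv:1003.0817.

\bibitem[WHW]{WHW} M.~Weber, D.~Hoffman and M.~Wolf, \emph{An embedded genus-one helicoid}, Ann. of Math. \textbf{169} (2009), 347--448.

\end{thebibliography}
\end{document}
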